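# Primitive Teichmüller curves in Prym eigenform loci in genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a new primitive Teichmüller curve in $\mathcal M_3$. It is generated by a Prym eigenform of discriminant $8$ in the principal stratum $\mathcal H(1,1,1,1)$, and its Veech group has index two in that of the regular octagon. We then prove that the Prym locus of this stratum contains no other primitive Teichmüller curve. This completes the classification of primitive Teichmüller curves in the Prym loci of genus three. The construction and the uniqueness proof can both be checked by hand.

## 1. Introduction

A translation surface $(X,\omega)$ is a *Veech surface* if its stabilizer $\mathrm{SL}(X,\omega)\subset \mathrm{SL}(2,\mathbb R)$ is a lattice. Its orbit is then closed and projects to a *Teichmüller curve* in $\mathcal M_g$. The surface and the curve are *primitive* if $\omega$ is not pulled back from a surface of lower genus.

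Primitive Teichmüller curves are rare. The known ones form a few infinite series, together with the sporadic curves of types $E_7$ and $E_8$. See [Mc5] for a survey and [La] for a recent series in genus $13$. The known examples in genus three lie in $\mathcal H(4)$, $\mathcal H(3,1)$ and $\mathcal H(2,2)$.

### 1.1. The genus 2 case

For non-square $D$, the eigenform locus $\Omega E_D(2)$ is a union of primitive closed orbits [Ca, Mc1], which are classified in [Mc2]. In contrast, McMullen proved that $\mathcal H(1,1)$ contains exactly one primitive Teichmüller curve, generated by the regular decagon [Mc3].

### 1.2. Prym loci in genus three

McMullen's Prym eigenform loci $\Omega E_D(\kappa)$ [Mc4] exist in genus three for
$$\kappa=(4),\quad (2,2)^{\rm hyp},\quad (2,2)^{\rm odd},\quad (1,1,2),\quad (1,1,1,1).$$
Lanneau and Nguyen determined their components for $\kappa=(4)$, where each component is a closed orbit [LN1], and for $\kappa=(2,2)^{\rm odd}$ and $(1,1,2)$ [LN2]. For $\kappa=(2,2)^{\rm hyp}$ all the surfaces are imprimitive.

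In the last three cases the loci have dimension greater than two, and one asks which closed orbits they contain. There are general finiteness theorems [LNW, EFW], but they produce no list. Computer-assisted work of Lanneau–Möller [LM] and Boulanger–Freedman [BF] shows that there is no primitive Teichmüller curve for $\kappa=(1,1,2)$ or $(2,2)^{\rm odd}$. The case $(1,1,1,1)$ was left open in [LM]. It has a different answer.

**Theorem A.** *The locus $\Omega E_8(1,1,1,1)$ contains a primitive Veech surface $S_0$. Its Veech group is conjugate to a subgroup of index two in the Veech group $\Delta(4,\infty,\infty)$ of the regular octagon. Its Teichmüller curve has genus zero, three cusps and one orbifold point, which has order two.*

To our knowledge, the decagon was until now the only known primitive Veech surface of genus at least two with only simple zeros.

**Theorem B.** *Let $(X,\omega)$ be a Prym form of genus three. Then $(X,\omega)$ is a primitive Veech surface if and only if either*

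1. *$(X,\omega)\in\Omega E_D(4)$ for a non-square discriminant $D$, or*
2. *$(X,\omega)\in \mathrm{GL}^+(2,\mathbb R)\cdot S_0$.*

**Remark 1.1.** The picture is thus the same as in genus two: an infinite series in the minimal stratum and a single curve in the principal stratum. The curves $E_7$ and $E_8$ come from pairs of multitwists that generate a lattice, and such pairs are classified [Le]. For $S_0$ we use *fractional* twists, which exist because the graphs of saddle connections have extra symmetries. We do not treat the Prym loci in genus four and five, nor surfaces without a Prym involution.

### 1.3. Split directions

The *dual graph* of a periodic direction has one vertex for each connected component of the union of the saddle connections in that direction, and one edge for each cylinder. The Prym involution acts on this graph. We call the direction *split* if no vertex is fixed.

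### 1.4. Strategy of the proof

1. In Section 3 we define two surfaces $S_0,S_1$ and check that a triangle group permutes them. This gives Theorem A.
2. In Section 4 we expand Möller's real multiplication and torsion conditions in plumbing coordinates near a cusp. The constant terms give multiplicative relations between circumferences, with exponents determined by the moduli. The linear terms constrain the twists.
3. In Section 5 we compare two intersection numbers to show that every non-arithmetic Veech surface in the Prym locus of $\mathcal H(1,1,1,1)$ has a split direction.
4. In Section 6 we solve the equations for the four types of split direction. Two types do not occur on primitive surfaces. Each of the other two occurs on at most one primitive Teichmüller curve.

The use of torsion at a cusp is due to McMullen [Mc3], and was developed in [BM, BHM, LM]. Our constant-term equations are close to the cross-ratio equations of [BM, BHM] and to the cusp expansions of modular embeddings in [MZ]. The plumbing expansion itself is classical [Y, HN]. What we add is the use of its linear terms as an obstruction, which replaces the enumeration of candidate surfaces.

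## 2. Background

### 2.1. Veech surfaces and Prym forms

We use the following standard facts about a Veech surface with trace field $K$ [V, GJ, KS].

- The direction of any saddle connection decomposes the surface into cylinders with commensurable moduli.
- The trace of any hyperbolic element of the Veech group generates $K$.
- The relative periods span a two-dimensional $K$-vector space.
- $K=\mathbb Q$ if and only if the surface covers a torus. Otherwise it is called *non-arithmetic*.

A *Prym form* is a surface $(X,\omega)$ with a holomorphic involution $\tau$ such that $\tau^*\omega=-\omega$ and the space $\Omega(X)^-$ of anti-invariant forms has dimension two. In genus three, $\tau$ has four fixed points and the intersection form on $H_1(X,\mathbb Z)^-$ has type $(1,2)$. The involution cannot fix a simple zero. We write $\mathrm{Prym}(\kappa)$ for the Prym forms in $\mathcal H(\kappa)$. The locus $\Omega E_D(\kappa)$ consists of those for which $\omega$ is an eigenform for real multiplication on the Prym variety by the quadratic order of discriminant $D$.

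### 2.2. The conjugate form

Let $(X,\omega)$ be a Prym form that is a non-arithmetic Veech surface, with periodic horizontal direction. After applying an upper triangular matrix we may assume:

- the relative classes $\mathsf x=[\mathrm{Re}\,\omega]$ and $\mathsf y=[\mathrm{Im}\,\omega]$ take values in $K$;
- the moduli $m_e$ (height over circumference) of the horizontal cylinders are integers.

We may still multiply $\omega$ by an element of $K^*$. Let $w_e$ denote the circumferences.

If $f$ is a hyperbolic affine map, the Galois conjugates of the plane $\langle\mathsf x,\mathsf y\rangle$ lie in distinct eigenspaces of the self-adjoint operator $f^*+(f^*)^{-1}$. They also lie in the four-dimensional space $H^1(X)^-$. Hence $K$ is real quadratic, $\omega$ is a Prym eigenform, and
$$H^1(X,\mathbb R)^-=\langle\mathsf x,\mathsf y\rangle\oplus\langle\mathsf x',\mathsf y'\rangle$$
is a symplectic direct sum. Here $a\mapsto a'$ is Galois conjugation, and we put $N(a)=aa'$. The orthogonality of $\mathsf x'$ and $\mathsf y$ reads
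$$\sum_e m_eN(w_e)=0. \tag{1}$$

We need the following case of Möller's torsion theorem.

**Theorem 2.1** (Möller [Mö1, Mö2]). *Let $(X,\omega)$ be a Prym form that is a non-arithmetic Veech surface. For every path $\gamma$ joining two zeros there is a class $c\in H_1(X,\mathbb Q)$ such that $\int_\gamma\eta=\int_c\eta$ for all $\eta\in\Omega(X)^-$.*

It follows that $P-\tau P$ is torsion in $\mathrm{Jac}(X)$ for every zero $P$. Indeed, if $\gamma$ joins $\tau P$ to $P$, the integral of an invariant form along $\gamma$ is half its period on the cycle $\gamma+\tau\gamma$.

For $s\in\mathbb H$, let $(X_s,\omega_s)$ be the surface in the orbit whose periods are $\mathsf x+s\mathsf y$.

**Lemma 2.2.** *There are a holomorphic map $\varphi:\mathbb H\to\mathbb H$ and forms $\omega'_s\in\Omega(X_s)^-$ such that*
$$\int_\gamma\omega'_s=\mathsf x(\gamma)'+\varphi(s)\,\mathsf y(\gamma)'$$
*for every cycle $\gamma$ relative to the zeros of $\omega_s$. The map $\varphi$ is not an isometry.*

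*Proof.* The plane $\langle\mathsf x',\mathsf y'\rangle$ is the symplectic complement in $H^1(X_s,\mathbb R)^-$ of a sub-Hodge structure. Its complexification therefore contains a line of holomorphic forms, which varies holomorphically with $s$. The intersection number of $\mathsf x'$ and $\mathsf y'$ is $\sum m_e(w_e')^2>0$, so this line is spanned by $\mathsf x'+\varphi(s)\mathsf y'$ with $\varphi(s)\in\mathbb H$. This gives the formula for closed cycles.

For a path $\gamma$, take $c$ from Theorem 2.1, applied to $X_s$. The choice $\eta=\omega_s$ gives $\mathsf x(\gamma)=\mathsf x(c)$ and $\mathsf y(\gamma)=\mathsf y(c)$. The choice $\eta=\omega_s'$ then gives the formula.

Finally, $\varphi$ intertwines the action of the Veech group with the Galois conjugate action. If $\varphi$ were an isometry, every element $g$ would satisfy $|\mathrm{tr}\,g|=|(\mathrm{tr}\,g)'|$. Then $\mathrm{tr}(g^2)$ would be rational, which is false for hyperbolic $g$. ∎

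## 3. A new Veech surface

We describe a surface tiled by numbered rectangles by two permutations, giving the right neighbour and the upper neighbour of each rectangle. Define $S_0$ by
$$\begin{aligned}
\text{right}&=(1\ 2\ 3\ 4\ 5)(6\ 7\ 8)(9\ 10)(11)(12\ 13)(14\ 15\ 16),\\
\text{up}&=(1\ 6\ 11\ 14)(2\ 7\ 9\ 4\ 12\ 15)(5\ 8\ 10\ 3\ 13\ 16),
\end{aligned}$$
where the rectangles in the three vertical cycles have widths $\sqrt2,\frac12,\frac12$. Define $S_1$ by
$$\begin{aligned}
\text{right}&=(1\ 2\ 3\ 4)(5\ 6\ 7)(8)(9\ 10)(11)(12\ 13\ 14),\\
\text{up}&=(1\ 11\ 12)(3\ 5\ 8)(2\ 7\ 9\ 13)(4\ 6\ 10\ 14),
\end{aligned}$$
with widths $1,1,\frac{\sqrt2}2,\frac{\sqrt2}2$. In both surfaces the six horizontal cycles, in the order written, form cylinders $C_1,\dots,C_6$. We give them the heights
$$2+\sqrt2,\quad 1+\sqrt2,\quad 1,\quad \sqrt2,\quad 1,\quad 1+\sqrt2 .$$
These are also their circumferences, so all six moduli equal $1$.

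In each case the commutator of the two permutations is a product of four disjoint transpositions. Hence $S_0,S_1\in\mathcal H(1,1,1,1)$. The zeros are the upper right corners of the following pairs of rectangles:
$$S_0:\ \{2,4\},\{6,8\},\{9,15\},\{11,13\};\qquad S_1:\ \{1,4\},\{5,7\},\{8,13\},\{10,11\}.$$
Set
$$T=\begin{pmatrix}1&1/2\\0&1\end{pmatrix},\qquad U=\begin{pmatrix}1&0\\4+2\sqrt2&1\end{pmatrix}.$$

**Proposition 3.1.** *The matrix $T$ exchanges $S_0$ and $S_1$. The matrix $U$ fixes both.*

*Proof.* **The action of $T$.** Both surfaces have eight horizontal saddle connections. The table lists the pairs $(i,j)$ for which one of them lies on the top of $C_i$ and the bottom of $C_j$.

| length | pairs $(i,j)$ |
|---|---|
| $1+\sqrt2$ | $(1,2),(6,1)$ |
| $\sqrt2$ | $(2,4),(4,6)$ |
| $1$ | $(1,5),(5,6),(2,3),(3,1)$ |

Each boundary circle contains at most two saddle connections, so the surfaces differ only by their twists. Define the twist of $C_i$ as the horizontal displacement between the midpoints of the longest saddle connections on its bottom and top, divided by the circumference. Modulo $1$, the twists are
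$$(0,0,\tfrac12,0,\tfrac12,0)\ \text{ for }S_0,\qquad (\tfrac12,\tfrac12,0,\tfrac12,0,\tfrac12)\ \text{ for }S_1 .$$
The matrix $T$ adds $\frac12$ to each twist.

**The action of $U$ on $S_0$.** The vertical cylinder $(1\ 6\ 11\ 14)$ has width $\sqrt2$ and circumference $4+4\sqrt2$. So $U$ acts on it as one full Dehn twist.

The right side of $V^+=(2\ 7\ 9\ 4\ 12\ 15)$ consists of four saddle connections $\sigma_0,\dots,\sigma_3$, each of length $2+\sqrt2$. They are the right sides of $\{2\},\{7,9\},\{4\},\{12,15\}$, and are glued to the left sides of $\{3\},\{8,10\},\{5\},\{13,16\}$. They therefore form the left side of $V^-=(5\ 8\ 10\ 3\ 13\ 16)$, in the *opposite* cyclic order.

Shear $V^+$ by $U$, keeping its left side fixed. Its right side moves up by $2+\sqrt2$, so $\sigma_i\mapsto\sigma_{i+1}$, with indices modulo $4$. Shear $V^-$ by $U$, keeping its right side fixed. Its left side moves down by $2+\sqrt2$, so again $\sigma_i\mapsto\sigma_{i+1}$. The maps on the three cylinders thus glue to an affine homeomorphism with derivative $U$.

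**The action of $U$ on $S_1$.** Remove the open cylinders $E^+=(2\ 7\ 9\ 13)$ and $E^-=(4\ 6\ 10\ 14)$, which have circumference $4+4\sqrt2$. Two pieces $H\supset(3\ 5\ 8)$ and $\tilde H\supset(1\ 11\ 12)$ remain, and they are translation equivalent. Each consists of:

- a cylinder of width $1$ and circumference $4+2\sqrt2$, whose sides are glued along two facing segments of length $1$;
- one further saddle connection, of length $1+2\sqrt2$.

On each piece $U$ acts as a full Dehn twist.

From left to right, the parts are arranged cyclically as $\tilde H,E^+,H,E^-$. Each side of $E^\pm$ contains exactly one saddle connection of length $3+2\sqrt2$. In $E^+$ these run along $\{13,2\}$ on the left and $\{2,7\}$ on the right. In $E^-$ they run along $\{4,6\}$ on the left and $\{14,4\}$ on the right. So the vertical offset across $E^\pm$ is $\pm(1+\sqrt2)$ modulo $4+4\sqrt2$.

The matrix $U$ adds $2+2\sqrt2$ to both offsets, which interchanges them. Exchanging $H$ with $\tilde H$ and $E^+$ with $E^-$ therefore identifies $U\cdot S_1$ with $S_1$. ∎

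*Proof of Theorem A.* **The lattice property.** The off-diagonal entries of $T$ and $U$ have product $2+\sqrt2=4\cos^2(\pi/8)$. So $G=\langle T,U\rangle$ is a triangle group $\Delta(4,\infty,\infty)$, conjugate to the Veech group of the octagon. The surfaces $S_0$ and $S_1$ are distinguished by the twist of $C_4$. By Proposition 3.1, the stabilizer $G_0$ of $S_0$ in $G$ is the kernel of the map $G\to\mathbb Z/2$ with $T\mapsto1$ and $U\mapsto0$. Thus $S_0$ is a Veech surface. The quotient $\mathbb H/G_0$ is a sphere with three cusps and one orbifold point of order two.

**The Veech group.** The three cusps correspond to the horizontal and vertical directions of $S_0$ and the vertical direction of $S_1$. These have $6$, $3$ and $4$ cylinders, so they stay distinct in $\mathbb H/\mathrm{SL}(S_0)$. A horizontal shear fixing $S_0$ preserves the twist of $C_4$, so it is a power of $T^2$. Hence the covering $\mathbb H/G_0\to\mathbb H/\mathrm{SL}(S_0)$ has degree one. Since $-\mathrm{Id}=(TU^{-1})^4\in G_0$, we get $\mathrm{SL}(S_0)=G_0$.

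**Primitivity.** The circumferences $1$ and $\sqrt2$ are incommensurable, so $S_0$ does not cover a torus. A cover of a genus two surface would be unramified of degree two, and would give a translation involution without fixed points. But every translation automorphism preserves $C_1$, and so fixes the only zero on its top.

**Real multiplication.** Rotate each rectangle of $S_0$ by $\pi$ and apply the permutation
$$(2\ 5)(3\ 4)(6\ 14)(7\ 16)(8\ 15)(9\ 13)(10\ 12).$$
This defines an involution $\tau$ with $\tau^*\omega=-\omega$. It has four fixed points, two in $C_1$ and two in $C_4$, so it is a Prym involution. By §2.2, $S_0$ is a Prym eigenform, with $K=\mathbb Q(\sqrt2)$.

The core curves of $C_4$, $C_1$, $(1\ 6\ 11\ 14)$ and $V^+$ are anti-invariant in homology; for the last one, note that $V^+$ and $V^-$ are homologous. The first two meet the last two with intersection matrix $\left(\begin{smallmatrix}1&0\\1&2\end{smallmatrix}\right)$. So the four curves form a basis of $H_1(S_0,\mathbb Z)^-$. Their periods span $\sqrt2\,\mathbb Z[\sqrt2]+4i\,\mathbb Z[\sqrt2]$, which is stable under multiplication by $\sqrt2$. Hence $D=8$. ∎

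## 4. Equations at a cusp

In this section $(X,\omega)$ is as in §2.2. To simplify formulas we multiply the forms $\omega_s$ and $\omega_s'$ by $2\pi i$.

### 4.1. The plumbing family

Let $\Gamma$ be the dual graph of the horizontal direction. For each vertex $v$, attach half-infinite cylinders to the corresponding union of saddle connections and compactify. This gives a Riemann surface $X_v$ with a meromorphic form $\omega$. The form has a simple pole $o_h$ for each half-edge $h$ at $v$. If $e=\{h,\bar h\}$, the residues satisfy $w_h=-w_{\bar h}=\pm w_e$. Also $w_{\tau h}=-w_h$, so $\tau$ acts freely on half-edges.

For each $h$, choose a zero $P_h\in X_v$ and a path from $P_h$ to $o_h$, compatibly with $\tau$. Then
$$z_h=\exp\Big(\frac1{w_h}\int_{P_h}\omega\Big)$$
identifies the half-infinite cylinder with the punctured unit disc. For small parameters $t=(t_e)$ with $t_{\tau e}=t_e$, let $X(t)$ be the stable curve obtained by the gluing $z_hz_{\bar h}=t_e$. It carries the involution $\tau$ and the form $\omega$. For $\mathrm{Im}\,s$ large and $q=e^{2\pi is}$, we have $X_s=X(t(q))$, where
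$$t_e(q)=\zeta_eq^{m_e},\qquad |\zeta_e|=1 .$$
The constants $\zeta_e$ record the twists.

Let $W$ be the space of all systems $(u_h)$ with $u_{\bar h}=u_{\tau h}=-u_h$ and with sum zero at each vertex. The anti-invariant stable forms on $X(t)$ form a bundle of rank two. Periods along the core curves, divided by $2\pi i$, map this bundle to $W$. At $t=0$ this is the residue map, which is onto. The space $W$ contains $(w_h)$ and $(w_h')$, and these are independent by (1). So the map is an isomorphism for small $t$. This has two consequences.

- If $\tau v\ne v$, then $X_v$ has genus zero. Otherwise there would be a nonzero anti-invariant form without residues.
- There is a unique holomorphic family of anti-invariant forms $\omega'(t)$ mapping to $(w_h')$. It satisfies $\omega'(t(q))=\omega'_s$.

Write $\omega'=\omega'(0)$. The form $\xi_h=w_h\omega'-w_h'\omega$ on $X_v$ is regular at $o_h$. Define
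$$\beta_h=\mathrm{Re}\int_{P_h}^{o_h}\xi_h,\qquad A_h=\frac{\xi_h}{dz_h}(o_h),\qquad \Psi_e(t)=\int_{P_h}^{P_{\bar h}}\big(w_h\omega'(t)-w_h'\omega\big),$$
where the last path follows the chosen paths and crosses the cylinder $e$. We also put
$$r_e=A_hA_{\bar h}t_e,\qquad R_e=r_e/w_e^2 .$$

If $X_v$ has genus zero, let $g_v$ be a rational function on $X_v$ whose only poles are at the points $o_h$, with principal parts
$$-\frac{A_{\bar h}\,t_e}{w_h\,z_h}.$$
It is unique up to a constant. Let $g_v[h]$ be the constant term of its Laurent series in $z_h$. When all the $X_v$ have genus zero, set
$$J_h=w_h\big(g_v[h]-g_v(P_h)\big),\qquad J_e=J_h+J_{\bar h}.$$
These are linear functions of $t$. The quantities $\beta_h$, $A_h$ and $J_h$ are unchanged when $h$ is replaced by $\tau h$.

**Lemma 4.1.** *The function $\Psi_e$ is holomorphic near $0$, and $\mathrm{Re}\,\Psi_e(0)=\beta_h+\beta_{\bar h}$. If all the $X_v$ have genus zero, then*
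$$\omega'(t)=\omega'+dg_v+O(|t|^2)\ \text{ on }X_v\text{ away from the poles},\qquad \Psi_e(t)=\Psi_e(0)+J_e+O(|t|^2).$$

*Proof.* Near the node $e$, the form $w_h\omega'(t)-w_h'\omega$ is a holomorphic section of the relative dualizing sheaf, with zero period on the core curve. So it equals
$$dF_h(z_h,t)-dF_{\bar h}(z_{\bar h},t),$$
where $F_h$ is holomorphic, $F_h(0,t)=0$ and $F_h(z,0)=A_hz+O(z^2)$, and likewise for $\bar h$.

Substitute $z_{\bar h}=t_e/z_h$. We see that the part of $w_h\omega'(t)$ linear in $t$ has polar part $d(-A_{\bar h}t_e/z_h)$ at $o_h$. A form on the sphere is determined by its polar parts, which gives the first expansion.

Now split the integral $\Psi_e$ at a point of the cylinder, and average over a core curve. This shows that $\Psi_e$ is the constant Laurent coefficient in $z_h$ of $\int_{P_h}(w_h\omega'(t)-w'_h\omega)$, plus the same expression for $\bar h$. Each coefficient can be computed on a fixed circle. The remaining assertions follow. ∎

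### 4.2. The equations

**Theorem 4.2.** *There is a function $\Theta(q)$, holomorphic near $0$, with $\vartheta:=\mathrm{Re}\,\Theta(0)<0$, such that the following hold.*

(a) *For every edge $e$, the function $\Psi_e(t(q))-m_eN(w_e)\Theta(q)$ is a purely imaginary constant.*

(b) *If a path $\gamma\subset X_v$ joins two zeros, then $\int_\gamma\omega=2\pi i\,\mathsf x(\gamma)$ and $\int_\gamma\omega'(t(q))=2\pi i\,\mathsf x(\gamma)'$ for all small $q$.*

*Proof.* Put $\Theta=2\pi i(\varphi(s)-s)$. The path defining $\Psi_e$ has $\mathsf y=m_ew_h$, and a path in $X_v$ between zeros has $\mathsf y=0$. So (a) and (b) follow from Lemma 2.2. By (a) and Lemma 4.1, $\Theta$ is a holomorphic function of $q$ near $0$.

In particular $\varphi(iy)/(iy)\to1$ as $y\to\infty$. Julia's lemma then gives $\mathrm{Im}\,\varphi(s)\ge\mathrm{Im}\,s$, that is, $\mathrm{Re}\,\Theta\le0$. If $\vartheta=0$, the maximum principle makes $\Theta$ constant. Then $\varphi$ is a real translation, contradicting Lemma 2.2. ∎

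Comparing constant terms gives, for every edge $e=\{h,\bar h\}$,
$$\beta_h+\beta_{\bar h}=\vartheta\,m_eN(w_e). \tag{E0}$$

Now suppose all the $X_v$ have genus zero. Let $m=\min m_e$, and call an edge *minimal* if $m_e=m$. Evaluate $g_v$ and $J_e$ at the vector with $t_e=\zeta_e$ for minimal edges and $t_e=0$ for the others. Comparing coefficients of $q^m$ gives a constant $\vartheta_1$ such that
$$J_e=\vartheta_1m_eN(w_e)\ \text{ for all }e,\qquad g_v(P)=g_v(Q)\ \text{ for all zeros }P,Q\in X_v. \tag{E1}$$

**Corollary 4.3.** *Call a vertex $v$ commensurable if $X_v$ has genus zero and its residues have rational ratios. No edge joins two commensurable vertices.*

*Proof.* At such a vertex $\xi_h$ has no poles, so it vanishes and $\beta_h=0$. But the right side of (E0) is nonzero. ∎

### 4.3. Pairs of pants

**Lemma 4.4.** *Let $X_v$ be a sphere with three poles, whose residues $w_1,w_2,w_3$ span $K$ over $\mathbb Q$. Put $\Delta=w_1w_2'-w_1'w_2$, which is nonzero and invariant under cyclic permutation. Then the first half-edge has*
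$$\beta_1=\Delta\log\Big|\frac{w_3}{w_2}\Big|,\qquad \log\Big|\frac{A_1}{\Delta}\Big|=\frac1{w_1}\sum_jw_j\log|w_j|,$$
$$\Delta J_1=w_1(w_3-w_2)R_1+w_1^2(R_2-R_3).$$

*Proof.* The function $f=\omega'/\omega$ is a coordinate on $X_v$. It sends the zero of $\omega$ to $\infty$ and the poles to $f_j=w_j'/w_j$. We have
$$f_2-f_1=\frac{\Delta}{w_1w_2},\qquad f_1-f_3=\frac{\Delta}{w_1w_3},$$
$$\xi_1=\Delta\,d\log\frac{f-f_2}{f-f_3},\qquad z_1=\prod_j(f-f_j)^{w_j/w_1}.$$
At $f_1$ the form $\xi_1$ equals $w_1^2\,df$. This gives the first two formulas, and shows that
$$g_v=-\sum_j\frac{R_j}{w_j(f-f_j)}.$$
The constant term of $1/(f-f_1)$ as a series in $z_1$ is
$$\sum_{j\ne1}\frac{w_j}{w_1(f_1-f_j)}=\frac{w_3^2-w_2^2}{\Delta}=-\frac{w_1(w_3-w_2)}{\Delta}.$$
The third formula follows. ∎

## 5. Existence of split directions

**Theorem 5.1.** *Every non-arithmetic Veech surface in $\mathrm{Prym}(1,1,1,1)$ has a split direction.*

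*Proof.* Call the zeros $P,\tau P,Q,\tau Q$. After a finite cover of the Teichmüller curve, we obtain a semistable family $\pi:\mathcal X\to\bar B$ with smooth total space, in which the zeros define four disjoint sections $Z_j$. The singular fibres lie over the cusps. The dual graph of each is a subdivision of the dual graph of the corresponding direction.

Let $\chi=2g(\bar B)-2+\#\{\text{cusps}\}$. Let $\delta_c$ be the number of nodes over the cusp $c$, and let $\lambda$ be the degree of the Hodge bundle. We use two facts from Chen–Möller [CM, §4 and Theorem 1.1].

- We have $\omega_\pi=\pi^*\mathcal L\otimes\mathcal O(\sum Z_j)$ with $\deg\mathcal L=\chi/2$. Adjunction then gives $Z_j^2=-\chi/4$ and $\omega_\pi^2=3\chi$.
- The sum of Lyapunov exponents, which equals $2\lambda/\chi$, is at most $2$ for a Teichmüller curve in $\mathcal H(1,1,1,1)$.

Noether's formula now gives
$$\sum_c\delta_c=12\lambda-\omega_\pi^2\le9\chi. \tag{2}$$

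The divisor $E=Z_P-Z_{\tau P}$ is torsion on every smooth fibre, and hence on the generic fibre. So there is a vertical $\mathbb Q$-divisor $\Phi$ such that $E+\Phi$ is numerically trivial. View the dual graph of the fibre over $c$ as a network of unit resistors. Since $E+\Phi$ has degree zero on each component, the coefficients of $\Phi$ form the potential of a unit current from $P$ to $\tau P$. Let $\mathcal R_c(P)$ be the effective resistance between these two points. Then
$$\sum_c\mathcal R_c(P)=E\cdot\Phi=-E^2=\chi/2 .$$
The same holds for $Q$. With (2) we obtain
$$\sum_c\big(\mathcal R_c(P)+\mathcal R_c(Q)\big)=\chi\ge\frac19\sum_c\delta_c. \tag{3}$$

We claim that $\mathcal R_c(P)+\mathcal R_c(Q)\le\delta_c/9$ at every cusp that is not split. At such a cusp some vertex $v_0$ is fixed by $\tau$. Say it contains $Q$ and $\tau Q$, so that $\mathcal R_c(Q)=0$. If $P$ also lies on a fixed vertex, the claim is clear.

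Otherwise $P$ is the only zero on its vertex $v$, so $X_v$ is a sphere with three poles. There is no loop at $v$, since the third residue would vanish. Each of the three edges at $v$ thus ends at $\tau v$ or at $v_0$. Extend the edges ending at $v_0$ by their images under $\tau$. We get three edge-disjoint paths from $v$ to $\tau v$. Send a current of $1/3$ along each. Since the effective resistance is the least energy of a unit flow, $\mathcal R_c(P)\le\delta_c/9$. This proves the claim.

Suppose now that no direction is split. Consider the direction of a saddle connection from $\{P,\tau P\}$ to $\{Q,\tau Q\}$. There the fixed vertex contains all four zeros, so both resistances vanish, while $\delta_c>0$. Summing over the cusps contradicts (3). ∎

**Remark 5.2.** The equality in (3) provides a check on Section 3. The orbifold $\mathbb H/G_0$ has $\chi=3/2$. Give each cylinder a resistance equal to the number of twists made in it by the primitive parabolic element. The cusps with $6$, $3$ and $4$ cylinders then contribute $1$, $0$ and $1/2$.

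## 6. Surfaces with a split direction

This section is devoted to the following theorem.

**Theorem 6.1.** *A primitive Veech surface in $\mathrm{Prym}(1,1,1,1)$ with a split direction lies in $\mathrm{GL}^+(2,\mathbb R)\cdot S_0$.*

### 6.1. The four cases

Assume the horizontal direction is split. All the $X_v$ are then spheres. The fixed points of $\tau$ all lie in invariant cylinders, two in each. So $\Gamma$ has exactly two invariant edges, each joining a vertex to its image. We call their half-edges *legs*.

Suppose first that $\Gamma$ has four vertices $v_1,v_2,\tau v_1,\tau v_2$. They are trivalent, and $v_1,v_2$ carry two legs in total. If both legs are at $v_1$, then two half-edges $h_1,h_2$ at $v_2$ satisfy $\bar h_1=h_2$ or $\bar h_1=\tau h_2$. In the first case the third residue at $v_2$ vanishes, which is impossible. In the second case $v_2$ has residues $(c,c,-2c)$ and is joined to $\tau v_2$, contradicting Corollary 4.3.

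So each vertex has one leg, and the other two edges at $v_1$ lead to $v_2$ or $\tau v_2$. After renaming, there are two possibilities. The leg is listed last.

- **Case A.** The residues are $(a,b,-a-b)$ at $v_1$ and $(-a,-b,a+b)$ at $v_2$. Both edges join $v_1$ to $v_2$.
- **Case B.** The residues are $(a,b,-a-b)$ at $v_1$ and $(-a,b,a-b)$ at $v_2$. The edge $a$ joins $v_1$ to $v_2$, and the edge $b$ joins $v_1$ to $\tau v_2$.

Otherwise $\Gamma$ has two vertices $v$ and $\tau v$. Then $X_v$ has two zeros and four poles, two of which are legs. Again there are two possibilities.

- **Case C.** The legs have residues $a,-a$. The other two half-edges form a loop and have residues $b,-b$.
- **Case D.** The other two half-edges lead to $\tau v$ and have equal residues.

By (1), the residues span $K$ over $\mathbb Q$ in every case. We will use repeatedly that a primitive surface has no nontrivial translation automorphism.

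**Claim 1.** *In Cases A and C, label the invariant edges $1$ and $2$. For a suitable choice of paths, $m_1=m_2$ and $\frac{\partial}{\partial t_1}(\Psi_1-\Psi_2)(0)=0$.*

*Proof.* The curve $X(0)$ has an involution $\sigma$ that preserves $\omega$, commutes with $\tau$, exchanges the edges $1$ and $2$, and preserves the other $\tau$-orbits of edges. In Case A it is induced by the isomorphism $X_{v_1}\to X_{\tau v_2}$ that matches residues. In Case C it equals $\tau j$ on $X_v$, where $j$ is the involution of $X_v$ exchanging poles with opposite residues.

The group $\langle\sigma,\tau\rangle$ acts freely on half-edges, so we can choose the paths equivariantly. Then exchanging $t_1$ and $t_2$ exchanges $\Psi_1$ and $\Psi_2$. Hence
$$\Psi_1-\Psi_2=(t_1-t_2)F(t)$$
with $F$ holomorphic. In particular $\Psi_1(0)=\Psi_2(0)$, so $m_1=m_2$ by (E0). By Theorem 4.2(a), $\Psi_1-\Psi_2$ vanishes along $t(q)$.

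If $\zeta_1=\zeta_2$, then $\sigma$ extends to a translation automorphism of $X_s$, which is excluded. Therefore $F(t(q))\equiv0$, and so $F(0)=0$. ∎

### 6.2. Case A

**Claim 2.** *Case A does not occur.*

*Proof.* By Lemma 4.4, $J_2$ does not involve $t_1$, while the coefficient of $t_1$ in $J_1$ is a nonzero multiple of $a^2-b^2$. Since $a/b$ is irrational, this contradicts Claim 1. ∎

### 6.3. Case B

**Claim 3.** *At most one Teichmüller curve has a direction of type B.*

*Proof.* By relabelling and scaling we may assume $a>b=1$. Denote the invariant edges, of circumferences $a\pm1$, by $\pm$. Put
$$\Delta=a-a',\qquad \rho=\frac{a+1}{a-1}.$$
Apply Lemma 4.4, with determinant $\Delta$ at $v_1$ and $-\Delta$ at $v_2$. The equations (E0) become
$$\vartheta m_aN(a)=\Delta\log\rho=-\vartheta m_b,\qquad \vartheta m_\pm N(a\pm1)=\mp2\Delta\log a. \tag{4}$$

**The circumferences.** By (4), some positive power of $a$ equals a positive power of $\rho$. At a prime of $K$ where $a$ has nonzero valuation, $\rho$ has valuation zero. So there is no such prime, and both $a$ and $\rho$ are units. By (4) their norms are negative, hence equal to $-1$.

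It follows that $n=a-1/a$ and $\rho-1/\rho=4/n$ are both positive integers. Thus $n\in\{1,2,4\}$. Since $N(a\pm1)=\pm n$, equation (4) gives $m_a=m_b$, $m_+=m_-$, and the following values.

| $n$ | relation | $m_\pm/m_a$ |
|---|---|---|
| $1$ | $\rho=a^3$ | $2/3$ |
| $2$ | $\rho=a=1+\sqrt2$ | $1$ |
| $4$ | $a=\rho^3$ | $3/2$ |

**The linear terms.** We evaluate as in (E1), so $R_e=0$ unless $e$ is minimal. For minimal edges, Lemma 4.4 gives
$$\frac{|R_a|}{\Delta^2}=\frac{\rho^{-1/a}}{a^2-1},\qquad \frac{|R_b|}{\Delta^2}=\frac{\rho^{-a}}{a^2-1},\qquad \frac{|R_\pm|}{\Delta^2}=a^{-2a/(a\pm1)}. \tag{5}$$
It also gives
$$\begin{aligned}
\Delta J_a&=-4aR_a+a^2(R_--R_+),\\
\Delta J_b&=4aR_b-(R_--R_+),\\
\Delta J_-&=-2(a^2-1)R_--2(a-1)^2(R_a-R_b).
\end{aligned}$$
By (E1) we have $J_a+J_b=0$, that is,
$$n(R_--R_+)=4(R_a-R_b). \tag{6}$$
If $n=1$, only the edges $\pm$ are minimal, and (6) gives $R_-=R_+$. If $n=4$, only $a$ and $b$ are minimal, and (6) gives $R_a=R_b$. Both conclusions contradict (5).

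**The twists.** So $a=1+\sqrt2$ and all edges are minimal. Now (5) gives $|R_a|=a^2|R_b|$ and $|R_-|=2|R_b|$. Equation (E1) also gives $J_-=-2J_b$. Together with (6) this reads
$$\frac{R_-}{2R_b}=\sqrt2-\frac{R_a}{aR_b}.$$
The left side has absolute value $1$, and the last term has absolute value $1+\sqrt2$. This is the equality case of the triangle inequality. Hence
$$R_a=a^2R_b,\qquad R_-=-2R_b,\qquad R_+=-2a^2R_b .$$
So both $X(0)$ and the line in $t$-space traced by $t(q)$ are determined. They determine the Teichmüller curve. ∎

### 6.4. Case C

**Claim 4.** *At most one primitive Teichmüller curve has a direction of type C.*

*Proof.* Choose a coordinate $x$ on $X_v$ with the legs at $0,\infty$ and the other poles at $k,1/k$, where $k^2\ne0,1$. Then
$$\omega=a\,d\log x+b\,d\log y,\qquad \omega'=a'\,d\log x+b'\,d\log y,\qquad y=\frac{x-k}{1-kx}.$$
Each $\xi_h$ is a nonzero multiple of $d\log x$ or $d\log y$, so all the $A_h$ are nonzero. The involution $j$ inverts $x$ and $y$, and exchanges the two zeros $P,Q$.

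By Theorem 4.2(b), the integrals of $d\log x$ and $d\log y$ from $Q$ to $P$ lie in $2\pi i\mathbb Q$. So $x(P)$ and $y(P)$ are roots of unity. Put
$$\mu=x(P)+x(P)^{-1},\qquad \nu=y(P)+y(P)^{-1}.$$
The equation $\omega(P)=0$ and the definition of $y$ give
$$\mu=\Big(k+\frac1k\Big)-\frac ba\Big(k-\frac1k\Big),\qquad \nu=\frac{(k+1/k)\mu-4}{k+1/k-\mu}. \tag{7}$$

**The circumferences.** Take $P$ as base zero for the leg at $0$, and $Q$ for the leg at $\infty$. The coefficient of $t_1$ in $g_v$ is a nonzero multiple of $1/x$. The flat coordinate at $0$ is proportional to $xy^{b/a}$, and in this coordinate $1/x$ has constant term $\frac ba(k-\frac1k)$. So, up to a common nonzero factor, the coefficients of $t_1$ in $J_1$ and $J_2$ are
$$\frac ba\Big(k-\frac1k\Big)-\frac1{x(P)}\qquad\text{and}\qquad x(P).$$
By Claim 1 they are equal. With (7) this yields
$$\frac ba\Big(k-\frac1k\Big)=\mu,\qquad k+\frac1k=2\mu,\qquad \mu\nu=2\mu^2-4. \tag{8}$$

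The numbers $\mu$ and $\nu$ are algebraic integers with all conjugates in $[-2,2]$. The last equation of (8) therefore shows that $\mu$ divides $4$, and that every conjugate of $\mu$ has absolute value at least $1$.

Let $n$ be the order of $x(P)^2$. The second property says that no integer prime to $n$ lies in $(n/3,n/2]$. This excludes $n=2$. It also excludes:

- odd $n\ge5$, by taking $(n-1)/2$;
- $n\equiv0 \pmod 4$ with $n\ge8$, by taking $n/2-1$;
- $n\equiv2 \pmod 4$ with $n\ge14$, by taking $n/2-2$.

So $n\in\{1,3,4,6,10\}$, and correspondingly $\mu^2=4,\ 1,\ 2,\ 3,\ (5\pm\sqrt5)/2$. The value $4$ gives $P=Q$. The value $1$ gives $k^2=1$. For the last two values, $\mu$ does not divide $4$. Hence $\mu^2=2$.

After replacing $x$ by $-x$ and exchanging the two ends of the loop if necessary, (8) gives $k=1+\sqrt2$ and $a=\sqrt2\,b$. So $X(0)$ and its form are determined up to scale. By (1), $m_b=2m_1$.

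**The twists.** Let $\Lambda(t)=\int_Q^P(\omega'(t)-\omega')$, along a path in $X_v$. This function is symmetric in $t_1,t_2$, and it vanishes along $t(q)$ by Theorem 4.2(b). Its linear part is
$$g_v(P)-g_v(Q)=c_1(t_1+t_2)+c_bt_b .$$
Here $c_1\ne0$, because $x(P)\ne x(Q)$. The coefficient of $t_b$ in $g_v$ is, up to an additive constant, odd under $j$. So it is a nonzero multiple of
$$\frac{x^2-1}{(x-k)(1-kx)},$$
and $c_b\ne0$ as well.

Since $m_b>m_1$, the lowest order term of $\Lambda(t(q))$ gives $\zeta_2=-\zeta_1$. By the implicit function theorem, the equation $\Lambda(t_1,-t_1,t_b)=0$ then determines $t_b$ as a function of $t_1$. So the germ traced by $t(q)$ is unique. ∎

### 6.5. Case D

**Claim 5.** *Case D does not occur.*

*Proof.* Scale so that the two equal residues are $1$, and call their orbit of edges $c$. Choose a coordinate $x$ with the legs at $0$ and $\infty$. Their residues are $w_0=-1-u$ and $w_\infty=-1+u$, with $u\in K\setminus\mathbb Q$. Then
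$$\omega=d\log F-u\,d\log x,\qquad \omega'=d\log F-u'\,d\log x,$$
where $xF$ is a quadratic polynomial.

By Theorem 4.2(b) we can scale $x$ so that the zeros $P,Q$ are $e^{\pm i\alpha}$, with $\alpha\in\pi\mathbb Q$ and $\sin\alpha\neq0$. They solve $xF_x=uF$, where $F_x=dF/dx$. So we may take
$$F=\frac1{w_0x}+C-\frac{x}{w_\infty},\qquad C=\frac{2\cos\alpha}{u}.$$

Suppose $C=0$. Then $x\mapsto-x$ preserves $\omega$. Extend this map to $X_{\tau v}$ so that it commutes with $\tau$. It changes the sign of both flat coordinates at each invariant edge, and it exchanges the gluing equations of the two edges $c$. So it defines a translation automorphism of $X_s$, which is excluded. Hence $C\ne0$.

Put $\Delta=u-u'$ and $M=|w_0w_\infty F(P)|$. Direct substitution gives
$$M^2=4\Big(\sin^2\alpha+\frac{\cos^2\alpha}{u^2}\Big). \tag{9}$$
Set $L_0=\log(M/|w_\infty|)$ and $L_\infty=\log(M/|w_0|)$. We have
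$$\xi_c=\Delta\,d\log x,\qquad \xi_0=-\Delta\,d\log(xF),\qquad \xi_\infty=\Delta\,d\log(F/x).$$
Thus (E0) for the two invariant edges reads
$$2\Delta L_0=\vartheta m_0N(w_0),\qquad -2\Delta L_\infty=\vartheta m_\infty N(w_\infty). \tag{10}$$
In particular $L_0$ and $L_\infty$ are nonzero. For $l=0,\infty$ we have $|z_l|=|Fx^{-u}/F(P)|^{1/w_l}$, and hence
$$|A_l|=|\Delta Cw_l|\,e^{L_l/w_l}.$$
Comparing principal parts gives
$$\Delta\,g_v=-r_c\frac{xF_x}{F}+\frac1C\Big(\frac{R_0}{x}+R_\infty x\Big).$$
Evaluate as in (E1). The condition $g_v(P)=g_v(Q)$ says that $R_0=R_\infty$. There are two subcases.

**The common value is nonzero.** Then $m_0=m_\infty$, and comparing absolute values gives $L_0/w_0=L_\infty/w_\infty$. With (10) we obtain $w_0'=-w_\infty'$. This is absurd, since $w_0+w_\infty=-2$.

**The common value is zero.** Then only $c$ is minimal, so $r_c\ne0$, and
$$\Delta J_0=-2r_cw_0^2,\qquad \Delta J_\infty=2r_cw_\infty^2 .$$
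By (E1) and (10), the number $n=w_0^2/w_\infty^2$ is rational and $L_0=nL_\infty$. We have $n\ne1$, because $w_0/w_\infty$ is irrational. Since $L_0-L_\infty=\frac12\log n$, we find
$$\frac{M^2}{w_0^2}=n^{1/(n-1)}>1,\qquad \frac{M^2}{w_\infty^2}=n^{n/(n-1)}>1 .$$
Both numbers are roots of rational numbers, so all their Galois conjugates have absolute value greater than $1$.

The ratio $w_0/w_\infty=(1+u)/(1-u)$ has rational square, so its conjugate is its negative. This means $u'=1/u$. Choose an automorphism of $\overline{\mathbb Q}$ sending $u$ to whichever of $u,1/u$ has absolute value greater than $1$. Since $\alpha\in\pi\mathbb Q$, equation (9) shows that it sends $M^2$ into $[0,4]$. But it sends one of $w_0^2,w_\infty^2$ to a number greater than $4$. This is a contradiction. ∎

*Proof of Theorem 6.1.* By Claims 2 and 5, the split direction has type B or C. By Claims 3 and 4, it suffices to find both types in the orbit of $S_0$.

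In the horizontal direction of $S_0$, the dual graph is the complete graph on the four zeros. So this direction is split of type B. In the vertical direction of $S_1$, the dual graph has two vertices, carrying the loops $(3\ 5\ 8)$ and $(1\ 11\ 12)$. Since $\tau$ exchanges $C_3$ and $C_5$, it exchanges these two vertices. So this direction is split of type C. ∎

## 7. Proof of the main result

*Proof of Theorem B.* The surfaces in item 1 are primitive Veech surfaces by [Mc4], and those in item 2 are by Theorem A.

Conversely, let $(X,\omega)\in\mathrm{Prym}(\kappa)$ be a primitive Veech surface of genus three. By §2.2 it lies in $\Omega E_D(\kappa)$ for a non-square $D$.

- If $\kappa=(4)$, we are in item 1.
- The case $\kappa=(2,2)^{\rm hyp}$ is impossible, because these eigenforms are double covers of genus two surfaces [LN2, Proposition 2.3].
- The loci $\mathrm{Prym}(1,1,2)$ and $\mathrm{Prym}(2,2)^{\rm odd}$ contain no primitive Teichmüller curve, by [LM, Theorem 1.2] and [BF, Theorem 1.1].
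- If $\kappa=(1,1,1,1)$, then $(X,\omega)$ has a split direction by Theorem 5.1. It lies in the orbit of $S_0$ by Theorem 6.1. ∎
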